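\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=14.5cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R^N}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\bK}{\mathbf K}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Uniform nondegeneracy of the anisotropic bubble]{Uniform nondegeneracy of the bubble for the critical $p$-Laplace equation with an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

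\begin{abstract}
We prove that the extremals of the Sobolev inequality
$$\mathcal S\|u\|_{L^{Np/(N-p)}(\R)}\le\|H(\nabla u)\|_{L^p(\R)},\qquad 1<p<N,$$
are non-degenerate for every norm $H$, with constants depending only on $N$ and $p$. If $H$ is smooth and elliptic, we obtain a uniform spectral gap, and we determine the kernel of the linearized equation under an optimal one-sided growth condition instead of finite energy. If $H$ is arbitrary, we show that the Sobolev deficit is equivalent to the energy excess over the closest bubble. Gradient stability follows, with the optimal exponents.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This paper is concerned with the {\it linear and nonlinear non-degeneracy} of the extremals of the sharp Sobolev inequality
\begin{equation}\label{sobolev}
\mathcal S\|u\|_{L^{q}(\R)}\le \|H(\nabla u)\|_{L^p(\R)},\quad u\in\cD^{1,p}(\R),
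\end{equation}
where $1<p<N$, $q:=p^*=\frac{Np}{N-p}$ and $H$ is a {\it gauge}, that is a convex, positively $1$-homogeneous function which is positive outside the origin. We set
$$p':=\frac p{p-1},\qquad \kappa:=\max_{\xi\ne0}\frac{H(-\xi)}{H(\xi)},\qquad \rho(x):=\max_{H(\xi)\le1}(-x\cdot\xi).$$
If $H$ is a norm, then $\kappa=1$ and $\rho$ is the dual norm.\\

By Aubin \cite{A} and Talenti \cite{T} in the Euclidean case, and by \cite{AFTL,CNV,VS} in general, equality holds in \eqref{sobolev} for the bubbles $U_{\lambda,z}(x):=\lambda^{-\frac{N-p}p}U(\frac{x-z}\lambda)$, where $\lambda>0$, $z\in\R$ and
$$U(x):=\left(\frac{\alpha}{1+\rho(x)^{p'}}\right)^{\frac{N-p}p},\qquad \alpha:=N^{\frac1p}\left(\frac{N-p}{p-1}\right)^{\frac{p-1}p}.$$
We call $H$ {\it elliptic} if it is $C^2$ and $D^2(H^2)$ is positive definite in $\R\setminus\{0\}$. The bubbles then solve
$$-\dive\big(H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=u^{q-1}\ \hbox{in }\R.$$
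The positive solutions of this equation were classified by Ciraolo, Figalli and Roncoroni \cite{CFR} in $\cD^{1,p}(\R)$, and by Le \cite{Le} without energy assumptions. Its linearization at $U$ is
\begin{equation}\label{lin}
-\dive(\cA\nabla\phi)=(q-1)U^{q-2}\phi\ \hbox{in }\R,\qquad \cA:=\tfrac1pD^2(H^p)(\nabla U),
\end{equation}
and dilations and translations produce the solutions
$$Z_0:=\frac{N-p}pU+x\cdot\nabla U,\qquad Z_i:=\partial_{x_i}U,\quad i=1,\dots,N.$$
For the Euclidean norm, Pistoia and Vaira \cite{PV} proved that these functions span the finite energy solutions of \eqref{lin}. Our first result removes both the restriction on the norm and the finiteness of the energy.

Let $\mathcal T$ be the set of functions in $C^1_c(\R)$ which are constant near the origin. Let $\cD^{1,2}_*$ be its completion with respect to $Q(\phi):=\int\cA\nabla\phi\cdot\nabla\phi$, and let $L^2_*:=L^2(\R,U^{q-2}dx)$. A {\it local solution} of \eqref{lin} is a function $\phi\in L^2_{loc}(\R)\cap H^1_{loc}(\R\setminus\{0\})$ with $\cA\nabla\phi\cdot\nabla\phi\in L^1_{loc}(\R)$ which satisfies \eqref{lin} weakly against $\mathcal T$. We write $\phi^\pm:=\max\{\pm\phi,0\}$.

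\begin{theorem}\label{main1}
Let $1<p<N$ and let $H$ be an elliptic gauge. There exist $c=c(N,p,\kappa)>0$ and an exponent $\gamma_H\ge1+c$ with the following properties.
\begin{itemize}
\item[(i)] A local solution $\phi$ of \eqref{lin} is a linear combination of $Z_0,\dots,Z_N$ if and only if
\begin{equation}\label{growth}
\liminf_{R\to\infty}R^{-N-\gamma_H}\int_{B_R(0)}\phi^-\,dx=0.
\end{equation}
\item[(ii)] The exponent is optimal: there is a local solution which is $O(|x|^{\gamma_H})$ at infinity and is not such a combination.
\item[(iii)] If $\phi\in\cD^{1,2}_*$ is orthogonal in $L^2_*$ to $U,Z_0,\dots,Z_N$, then
$$Q(\phi)\ge(q-1+c)\int_{\R}U^{q-2}\phi^2\,dx.$$
\end{itemize}
For the Euclidean norm, $\gamma_H$ is the positive root of $(p-1)\gamma^2+(N-p)\gamma=2N$.
\end{theorem}

Condition \eqref{growth} holds whenever $\phi\ge-C(1+|x|)$. It also holds for $\phi\in L^2_*$, by the Cauchy--Schwarz inequality and the bound $U^{2-q}\le C(1+|x|)^{N+2}$. Hence (i) contains the theorem of \cite{PV}.\\

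For a general gauge, for instance a crystalline one, equation \eqref{lin} makes no sense, but non-degeneracy has a nonlinear formulation. Regard $U$ also as a function of $\rho$, and put
$$b:=|U'(\rho)|=H(\nabla U),\qquad\theta:=x/\rho,\qquad X:=-b^{p-1}\theta.$$
Then $X$ is a subgradient of $H^p/p$ at $\nabla U$ a.e., and $-\dive X=U^{q-1}$. We define
\begin{gather*}
D(x,\xi):=H(\xi)^p-H(\nabla U)^p-pX\cdot(\xi-\nabla U)\ge0,\\
\cE(u):=\int_{\R}D(x,\nabla u)\,dx,\qquad \delta(u):=\int_{\R}\big(H(\nabla u)^p-H(\nabla U)^p\big)\,dx.
\end{gather*}
The {\it energy excess} $\cE$ is the nonlinear counterpart of $Q$. When $\|u\|_q=\|U\|_q$, in which case we say that $u$ is {\it normalized}, $\delta(u)$ is the deficit in \eqref{sobolev}. It is invariant under the group $\mathcal G$ generated by the translations, the dilations which preserve $\|u\|_q$, and the reflection $u\mapsto-u(-\,\cdot)$.

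\begin{theorem}\label{main2}
Let $1<p<N$ and let $H$ be any gauge. There exists $C=C(N,p,\kappa)$ such that every normalized $u\in\cD^{1,p}(\R)$ satisfies
$$\delta(u)\le\inf_{v\in\mathcal Gu}\cE(v)\le C\,\delta(u).$$
If $u\ge0$, translations and dilations suffice.
\end{theorem}

Let $\mathcal M$ be the set of nonnegative multiples of the elements of $\mathcal GU$.

\begin{corollary}\label{cor}
For any gauge $H$ and any $u\in\cD^{1,p}(\R)\setminus\{0\}$,
\begin{equation}\label{stab}
1-\frac{\mathcal S^p\|u\|_q^p}{\|H(\nabla u)\|_p^p}\ge c\inf_{V\in\mathcal M}\left(\frac{\|H(\nabla u-\nabla V)\|_p}{\|H(\nabla u)\|_p}\right)^{2p},\qquad c=c(N,p,\kappa)>0.
\end{equation}
The exponent $2p$ cannot be lowered when $H$ is the $\ell^1$ norm. If $H$ is elliptic, it can be replaced by $\max\{2,p\}$, with $c=c(N,p,H)$.
\end{corollary}

Section \ref{sec-1} contains an interpolation inequality for $\cE$, which takes the place of a compact embedding and uses only the convexity of $H$. In Section \ref{sec-2} we combine it with the quantitative Wulff inequality in $\mathbb R^{N+3}$ to prove Theorem \ref{main2} and Corollary \ref{cor}. Theorem \ref{main1} is deduced in Section \ref{sec-3}.\\

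Much is known for the Euclidean norm. Non-degeneracy goes back to Rey \cite{R} and Bianchi and Egnell \cite{BE} for $p=2$. The spectral gap is due to Figalli and Neumayer \cite{FN} for $p\ge2$ and to Figalli and Zhang \cite{FZ} for all $p$. The latter paper proves gradient stability with the optimal exponent $\max\{2,p\}$; see Zhou and Zou \cite{ZZ} for the dependence on the dimension. The whole spectrum in $L^2_*$ was computed by Yitian Zhang \cite{Z}, and power weights are treated in \cite{DT,DDGL}.

For other norms, sharp stability was proved by Figalli, Maggi and Pratelli \cite{FMP,FMP2} when $p=1$, and by Figalli, van Hintum and Tiba \cite{FHT} for logarithmic Sobolev inequalities. Antonini, Ciraolo and Gatti \cite{ACG} obtained stability for the critical equation, with some H\"older exponent, for elliptic norms of class $C^{3,\beta}$. To our knowledge Theorems \ref{main1} and \ref{main2} and Corollary \ref{cor} are new for non-Euclidean norms. We have not found the threshold $\gamma_H$ in the literature even for the $p$-Laplacian with $p\ne2$.

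Several ideas are borrowed. Symmetrization and one-dimensional transport were used for the stability of the Sobolev inequality by Cianchi, Fusco, Maggi and Pratelli \cite{CFMP}, building on \cite{CNV}. Neumayer \cite{N} observed that convexity reduces gradient stability to an estimate without derivatives. Weighted inequalities of Orlicz type, related to Lemma \ref{hardy}, appear in \cite{FZ}. The entropy inequality behind Lemma \ref{poinc} comes from Bobkov and Ledoux \cite{BL} and Gentil \cite{G}. The angular operator of Section \ref{sec-3} is the Hilbert--Brunn--Minkowski operator, whose first nontrivial eigenspace was found by Hilbert (see \cite{KM}), and the discussion of the radial equations follows the scheme of \cite{PV}.

\section{Some inequalities for the energy excess}\label{sec-1}

A linear change of variables transforms $H$ into a gauge with the same $\kappa$ and multiplies all integrals by the same factor. By John's theorem we may therefore assume that $H(\xi)\simeq|\xi|$ and $\rho(x)\simeq|x|$. Here and below, $c$, $C$ and the constants implicit in $\simeq$ depend only on $N,p,\kappa$; any further dependence is shown by a subscript. We put $K:=\{\rho\le1\}$ and use polar coordinates $x=r\theta$, $\theta\in\partial K$, with the measure $d\theta$ for which $dx=r^{N-1}dr\,d\theta$.

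Recall that $-x\cdot\xi\le\rho(x)H(\xi)$, and that $H(-\nabla\rho)=1$ and $\theta\cdot\nabla\rho=1$ a.e. A computation gives
\begin{equation}\label{b}
b=k\rho^{\frac1{p-1}},\quad\hbox{where}\quad k:=aU^{q/p},\quad a:=\frac{N-p}{(p-1)\alpha}.
\end{equation}
The convex function $W:=\rho^{p'}/p'$ has Legendre transform $W^*(\zeta)=H(-\zeta)^p/p$, and $\nabla U=-k\nabla W$. The function
$$\Gamma(x,\zeta):=W(x)+W^*(\zeta)-x\cdot\zeta\ge0$$
is convex in $\zeta$ and vanishes at $\zeta=\nabla W(x)$. We have
\begin{equation}\label{D}
D(x,\xi)=H(\xi)^p+(p-1)b^p+pb^{p-1}\theta\cdot\xi=pk^p\,\Gamma(x,-\xi/k)=pb^p\,\Gamma(\theta,-\xi/b).
\end{equation}
Let $G(s):=s^2$ for $|s|\le1$ and $G(s):=|s|^p$ for $|s|\ge1$. Then
\begin{equation}\label{point}
b^pG\left(\frac{\theta\cdot(\xi-\nabla U)}b\right)\le CD(x,\xi),\qquad |\xi|^p\le C\big(D(x,\xi)+b^p\big).
\end{equation}
Indeed, put $s=-\theta\cdot\xi/b$, so that the argument of $G$ is $1-s$. Then $D/b^p\ge s^p-1-p(s-1)$ if $s\ge0$, and $D/b^p\ge|s/\kappa|^p+p-1$ if $s<0$. This gives the first bound. The second follows from Young's inequality.

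In this section and the next we write $\phi:=u-U$ and
$$\cR(u):=\int_{\R}(U+|\phi|)^{q-2}\phi^2\,dx.$$
Since $-\dive X=U^{q-1}$, we have
\begin{equation}\label{id}
\cE(u)=\delta(u)+p\int_{\R}U^{q-1}(U-u)\,dx.
\end{equation}
If $u$ is normalized, the last term equals $\frac pq\int(|u|^q-U^q-qU^{q-1}\phi)$. Hence
\begin{equation}\label{id2}
\cE(u)-\delta(u)\simeq\cR(u)\qquad\hbox{for normalized }u.
\end{equation}
This proves the first inequality of Theorem \ref{main2}. Moreover $\cE(u)\le\delta(u)+C$ by \eqref{id} and H\"older's inequality, so the second one needs a proof only for small $\delta(u)$.

\begin{lemma}\label{hardy}
If $u$ is Lipschitz with compact support, then $\int_{\R}b^pG(\phi/U)\,dx\le C\cE(u)$.
\end{lemma}
\begin{proof}
On each ray we use the variable $\tau=U(r)\in(0,U(0))$ and put $h:=d\phi/d\tau=-\partial_r\phi/b$. Then $\phi/U=\frac1\tau\int_0^\tau h$. The measure $b^pr^{N-1}dr$ becomes $w(\tau)d\tau$, where
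$$w=r^{N-1}b^{p-1}=\int_0^rU(s)^{q-1}s^{N-1}ds$$
is nonincreasing in $\tau$. Let $m:=\min\{2,p\}>1$. We have $G\simeq\Phi^m$ for an even convex function $\Phi$: take $\max\{|s|,|s|^{p/2}\}$ if $p\ge2$ and $\int_0^{|s|}\min\{t^{2/p-1},1\}dt$ if $p<2$. Jensen's inequality and Hardy's inequality in $L^m(0,T)$ give
$$\int_0^TG\Big(\frac1\tau\int_0^\tau h\Big)d\tau\le C\int_0^TG(h)\,d\tau\quad\hbox{for all }T\le U(0).$$
Since $w$ is a superposition of indicator functions of such intervals, the same inequality holds with the weight $w$. We integrate in $\theta$ and use \eqref{point}.
\end{proof}

The next Poincar\'e inequality has a small constant on small cubes, although no ellipticity is assumed.

\begin{lemma}\label{poinc}
Let $\eta>0$, let $S$ be a closed cube with ${\rm osc}_SW\le\eta$, and let $f$ be Lipschitz on $S$, with $|f|\le\eta$ and mean value $f_S$. Then
$$\int_S|f-f_S|^2dx\le C\eta\int_S\Gamma(x,\nabla W-\nabla f)\,dx.$$
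\end{lemma}
\begin{proof}
Put $v:=W-f$ and, for $0<t<\frac12$ and $z\in S$,
$$v_t(z):=\min\{(1-t)v(x)+tW(y):\ x,y\in S,\ (1-t)x+ty=z\}.$$
The Pr\'ekopa--Leindler inequality states that
$$\int_Se^{-v_t/\eta}\ge\Big(\int_Se^{-v/\eta}\Big)^{1-t}\Big(\int_Se^{-W/\eta}\Big)^t.$$
Since $x=z-\frac t{1-t}(y-z)$, the quotients $(v-v_t)/t$ are uniformly bounded. At the points where $v$ is differentiable,
$$\limsup_{t\to0}\frac{v(z)-v_t(z)}t\le v(z)+\sup_y\big\{(y-z)\cdot\nabla v(z)-W(y)\big\}=\Gamma(z,\nabla v(z))-f(z).$$
Let $\nu$ be the probability measure on $S$ proportional to $e^{-W/\eta}dx$, and let $F:=e^{f/\eta}$. We subtract $\int_Se^{-v/\eta}$ from both sides of the Pr\'ekopa--Leindler inequality, divide by $t$ and let $t\to0$. Fatou's lemma yields
$$\int F\log F\,d\nu-\int F\,d\nu\,\log\int F\,d\nu\le\frac1\eta\int F\,\Gamma(x,\nabla v)\,d\nu.$$
As $e^{-1}\le F\le e$, the left-hand side is at least $c\,{\rm Var}_\nu F\ge c\eta^{-2}{\rm Var}_\nu f$. The density of $\nu$ lies between $e^{-1}/|S|$ and $e/|S|$, and the lemma follows.
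\end{proof}

\begin{proposition}\label{interp}
For any $\e>0$ there exist $L_\e,C_\e\ge1$ such that every Lipschitz function $u$ with compact support satisfies
$$\cR(u)\le\e\,\cE(u)+C_\e\,\cE(u)^{q/p}+C_\e\Big(\int_{\{\rho<L_\e\}}\min\{|\phi|,1\}\,dx\Big)^2.$$
\end{proposition}
\begin{proof}
Let $\ell\ge1$ and $\eta\in(0,1)$. We split the integral $\cR(u)$ into three parts.
\begin{itemize}
\item {\it The region $|\phi|>\eta U$.} Put $\psi:=(|\phi|-\eta U/2)^+$. By \eqref{point} and Lemma \ref{hardy},
$$\int_{\R}|\nabla\psi|^p\le C\cE(u)+C\int_{\{|\phi|>\eta U/2\}}b^p\le C_\eta\cE(u).$$
In this region $U+|\phi|\le C_\eta\psi$. By the Sobolev inequality, its contribution is at most $C_\eta\cE(u)^{q/p}$.

\item {\it The region $|\phi|\le\eta U$, $\rho>\ell$.} By \eqref{b}, the integrand is at most $CU^qG(\phi/U)\le C\ell^{-p'}b^pG(\phi/U)$. By Lemma \ref{hardy}, the contribution is at most $C\ell^{-p'}\cE(u)$.

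\item {\it The region $|\phi|\le\eta U$, $\rho\le\ell$.} Let $f$ be the truncation of $\phi/k(0)$ at the levels $\pm\eta'$, where $\eta':=\eta U(0)/k(0)$. In this region the integrand is at most $C_\ell f^2$. Since $k\le k(0)$, at a.e.\ point of $\R$ we have $\nabla f=t\nabla\phi/k$ for some $t\in[0,1]$. By convexity and \eqref{D},
$$\Gamma(x,\nabla W-\nabla f)\le\Gamma(x,\nabla W-\nabla\phi/k)=\frac{D(x,\nabla u)}{pk^p}.$$
We cover $\{\rho\le\ell\}$ by non-overlapping cubes $S\subset\{\rho<2\ell\}$ of side $c_{\ell,\eta}$, on which ${\rm osc}\,W\le\eta'$. Lemma \ref{poinc} gives
$$\int_Sf^2\le C_\ell\,\eta\int_SD(x,\nabla u)+\frac1{|S|}\Big(\int_S|f|\Big)^2.$$
Hence the contribution is at most $C_\ell\,\eta\,\cE(u)+C_{\ell,\eta}\big(\int_{\{\rho<2\ell\}}\min\{|\phi|,1\}\big)^2$.
\end{itemize}
It remains to choose first $\ell$ large and then $\eta$ small.
\end{proof}

\section{Proof of Theorem \ref{main2} and of Corollary \ref{cor}}\label{sec-2}

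We call $u$ {\it admissible} if it is nonnegative, normalized, Lipschitz and compactly supported.

\subsection{The radial case}

\begin{lemma}\label{radial}
Let $u=f(\rho)$ be admissible, with $f$ nonincreasing. Then $\delta(u)>0$ and, after a dilation of $u$, $\cE(u)\le C\delta(u)$.
\end{lemma}
\begin{proof}
Write $\delta=\delta(u)$ and let $[0,r_0]$ be the support of $f$. Define the increasing $C^1$ diffeomorphism $T:(0,r_0)\to(0,\infty)$ by
$$\int_0^rf^qt^{N-1}dt=\int_0^{T(r)}U^qt^{N-1}dt.$$
Young's inequality gives $|f'|^p\ge pa^{p-1}Tf^{q/p'}|f'|-(p-1)a^pT^{p'}f^q$. Put $m:=1+q/p'=q(1-1/N)$. Integrating, and using Tonelli's theorem in the first term, we get
$$\int_0^{r_0}|f'|^pr^{N-1}dr\ge\frac{pa^{p-1}}m\int_0^{r_0}f^m(r^{N-1}T)'\,dr-(p-1)a^p\int_0^\infty U^qr^{p'+N-1}dr.$$
By \eqref{b}, equality holds for $f=U$ and $T(r)=r$.

We now write $T=e^s$, $r=e^{s+\sigma(s)}$, $J:=1+\sigma'>0$ and
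$$P(s):=e^{Ns}U(e^s)^q=\alpha^Ne^{Ns}(1+e^{p's})^{-N}.$$
The definition of $T$ reads $r^Nf^q=P/J$. Subtracting the equality for $U$ from the inequality for $f$, and using $e^sP^{-1/N}\ge c$, we find
\begin{equation}\label{amgm}
\delta\ge c\int_{\mathbb R}e^sP^{1-\frac1N}\big((N-1)J^{\frac1N}+J^{\frac1N-1}-N\big)ds\ge c\int_{\mathbb R}P\min\{\sigma'^2,1\}\,ds.
\end{equation}
Since $r_0<\infty$, $\sigma$ is not constant, so $\delta>0$. We may assume that $\delta$ is small.

The function $\log P$ is concave, with bounded first and second derivatives. Since $f$ is nonincreasing, $(P/J)'\le NJr^Nf^q=NP$. Therefore, if $J(s_0)\ge2$, then
$$\frac1{J(s)}\le\frac1{P(s)}\Big(\frac{P(s_0)}2+N\int_{s_0}^sP\Big)\le\frac34\quad\hbox{for }s_0\le s\le s_0+c,$$
and \eqref{amgm} gives $P(s_0)<C_0\delta$ for a constant $C_0$. Consequently, on the interval $I=[s_-,s_+]:=\{P\ge C_0\delta\}$, which contains $0$, we have $|\sigma'|\le1$ and $\int_IP\sigma'^2\le C\delta$.

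A dilation of $u$ adds a constant to $\sigma$, so we may assume that $\sigma(0)=0$. For $s\ge0$ we have $\hat P(s):=\int_s^\infty P\simeq P(s)$, and
$$\int_0^{s_+}P\sigma^2+(\hat P\sigma^2)(s_+)=2\int_0^{s_+}\hat P\sigma\sigma'\le\frac12\int_0^{s_+}P\sigma^2+C\delta.$$
We argue in the same way for $s\le0$. Since $P(s_\pm)=C_0\delta$, we obtain
\begin{equation}\label{sig}
\int_IP(\sigma^2+\sigma'^2)+|P\sigma|(s_-)+|P\sigma|(s_+)+\int_{\mathbb R\setminus I}P\le C\delta.
\end{equation}
Put $\beta:=1-1/q$ and $h:=\log P(s+\sigma)-\log P(s)$. Then $|h|\le C|\sigma|$ and $|h-\sigma P'/P|\le C\sigma^2$. On $I$ it follows that
$$J^\beta e^{\beta h}\ge J^\beta(1+\beta h)\ge1+\beta\frac{(P\sigma)'}P-C(\sigma^2+\sigma'^2).$$
By \eqref{sig},
$$\int_0^\infty U^{q-1}fr^{N-1}dr=\int_{\mathbb R}PJ^\beta e^{\beta h}ds\ge\int_{\mathbb R}P\,ds-C\delta=\int_0^\infty U^qr^{N-1}dr-C\delta.$$
The conclusion follows from \eqref{id}.
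\end{proof}

\subsection{A lifting to $\mathbb R^{N+3}$}
We use two known results. The first is the P\'olya--Szeg\H o inequality for convex symmetrization (\cite{AFTL}, and \cite{VS} when $H$ is not even): {\it if $u\ge0$ is Lipschitz with compact support, and $u^\star$ is the nonincreasing function of $\rho$ equimeasurable with $u$, then $u^\star$ is Lipschitz and}
\begin{equation}\label{PS}
\int_{\R}H(\nabla u^\star)^p\le\int_{\R}H(\nabla u)^p.
\end{equation}
The second is the quantitative Wulff inequality \cite[Theorem 1.1]{FMP}: {\it let $\bK\subset\mathbb R^n$ be a bounded open convex set containing the origin, with support function $h_\bK$. If $E$ has finite perimeter and $|E|=\lambda^n|\bK|\in(0,\infty)$, then}
\begin{equation}\label{wulff}
\int_{\partial^*E}h_\bK(\nu_E)\,d\mathcal H^{n-1}\ge n|\bK|^{\frac1n}|E|^{1-\frac1n}\Big(1+c_n\inf_{z\in\mathbb R^n}\frac{|E\triangle(z+\lambda\bK)|^2}{|E|^2}\Big).
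\end{equation}
Both sides equal $n|\bK|$ for $E=\bK$. We apply \eqref{wulff} to a single set in higher dimension, so that one translation serves all the level sets of $u$ at once.

\begin{proposition}\label{weak}
For any $L\ge1$ there exists $C_L$ such that, if $u$ is admissible and $\delta(u)\le1/C_L$, then after a dilation and a translation of $u$
$$\int_{\{\rho<L\}}\min\{|u-U|,1\}\,dx\le C_L\,\delta(u)^{1/2}.$$
\end{proposition}
\begin{proof}
In this proof all constants may depend on $L$. Write $\delta=\delta(u)$. By \eqref{PS}, Lemma \ref{radial} and \eqref{id2}, after a dilation we have
\begin{equation}\label{star}
0<\delta(u^\star)\le\delta,\qquad\cE(u^\star)+\cR(u^\star)\le C\delta.
\end{equation}
Let $\Lambda:=(2L)^{p'}/p'$ and $\tau:=U(2L)$. Define $g(t):=0$ for $t\le\tau$ and
$$g(t):=\Lambda-\frac1{p'}\big(\alpha t^{-\frac p{N-p}}-1\big)\quad\hbox{for }t\ge\tau,$$
so that $g(U)=(\Lambda-W)^+$. The functions $g^2$, $g^3$ and $\omega:=g^2(g')^p/p$ are bounded and have bounded Lipschitz derivatives. For a Lipschitz function $v\in\cD^{1,p}(\R)$ we consider the bounded set
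$$E_v:=\{(x,y)\in\R\times\mathbb R^3:\ |y|<g(v(x))\},\qquad|E_v|=\frac{4\pi}3\int_{\R}g(v)^3.$$
Let $n:=N+3$. The set $\bK:=E_U=\{W(x)+|y|<\Lambda\}$ is convex. For a unit vector $e\in\mathbb R^3$,
$$h_\bK(\zeta,e)=\max_{W(x)\le\Lambda}\big(x\cdot\zeta+\Lambda-W(x)\big)\le\Lambda+\tfrac1pH(-\zeta)^p,$$
with equality if $\zeta=\nabla W(x)$ and $W(x)<\Lambda$. Up to an $\mathcal H^{n-1}$-null set, $\partial E_v$ consists of the points $(x,g(v(x))e)$ with $g(v(x))>0$, and there $\nu\,d\mathcal H^{n-1}=g(v)^2(-\nabla[g(v)],e)\,dx\,de$. Hence
$$\int_{\partial^*E_v}h_\bK(\nu)\,d\mathcal H^{n-1}\le\mathcal P(v):=4\pi\int_{\R}\big(\omega(v)H(\nabla v)^p+\Lambda g(v)^2\big),$$
with equality for $v=U$. By \eqref{wulff},
$$\mathcal F(v):=\mathcal P(v)-n|\bK|^{\frac1n}|E_v|^{1-\frac1n}\ge0=\mathcal F(U).$$

We first expand $\mathcal F$ at $U$. Let $\Omega(t):=\int_0^t\omega$. From $H(\nabla v)^p=D(x,\nabla v)+pX\cdot\nabla v-(p-1)b^p$ and an integration by parts,
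\begin{gather*}
\frac{\mathcal P(v)}{4\pi}=\int_{\R}\omega(v)D(x,\nabla v)+\int_{\R}\Psi(x,v),\\
\Psi(x,t):=pU^{q-1}\Omega(t)-(p-1)b^p\omega(t)+\Lambda g(t)^2.
\end{gather*}
Both $\Psi(x,t)$ and $g(t)^3$ vanish for $t\le\tau$, and their $t$-derivatives are bounded and Lipschitz, uniformly in $x$. With $\psi:=v-U$, their first order Taylor remainders at $t=U(x)$ are thus bounded by
$$C\min\{\psi^2,|\psi|\}\,\mathbf 1_{\{\max\{v,U\}>\tau\}}\le C(U+|\psi|)^{q-2}\psi^2.$$
If $\cR(v)\le1$, we also have $\int_{\{\rho\le2L\}}|\psi|\le C\cR(v)^{1/2}$. In that case, therefore,
\begin{equation}\label{exp}
\big||E_v|-|\bK|\big|\le C\cR(v)^{\frac12},\qquad\Big|\mathcal F(v)-\int_{\R}j(\rho)\psi\Big|\le C\big(\cE(v)+\cR(v)\big),
\end{equation}
for a bounded function $j$, supported in $[0,2L]$ and independent of $v$. For $v=U+\e\chi(\rho)$ with $\chi\in C_c^\infty(0,\infty)$, formula \eqref{D} gives $\cE(v)+\cR(v)=O(\e^2)$. Since $\mathcal F\ge0$ and $\e$ may have either sign, $j=0$ a.e. By \eqref{star} and \eqref{exp} we conclude that
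$$\mathcal F(u^\star)\le C\delta,\qquad\big||E_{u^\star}|-|\bK|\big|\le C\delta^{1/2}.$$

Next we return to $u$. We apply \eqref{PS} to $\Phi(u)$, where $\Phi(t):=\int_0^t(\|\omega\|_\infty-\omega)^{1/p}$. Since $\Phi(u)^\star=\Phi(u^\star)$, we get
$$\int_{\R}\omega(u)H(\nabla u)^p-\int_{\R}\omega(u^\star)H(\nabla u^\star)^p\le\|\omega\|_\infty\big(\delta-\delta(u^\star)\big)\le C\delta.$$
The other terms of $\mathcal F$, and the volume $|E_u|$, are unchanged by rearrangement. Hence $\mathcal F(u)\le C\delta$. Now \eqref{wulff} and the identity $|\lambda\bK\triangle\bK|=\big||E_u|-|\bK|\big|$ provide a point $z=(x_0,y_0)$ with $|E_u\triangle(z+\bK)|\le C\delta^{1/2}$. We translate $u$ so that $x_0=0$. Comparing the volumes of the sections over each $x$, we obtain
$$\int_{\R}|g(u)^3-g(U)^3|\le C\delta^{1/2}.$$
Finally, $g^3$ is nondecreasing and has positive derivative on $(\tau,\infty)$, which contains $[U(L),U(0)]$. Thus $|g(u)^3-g(U)^3|\ge c\min\{|u-U|,1\}$ on $\{\rho<L\}$.
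\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Let $u$ be admissible, with $\delta=\delta(u)$ small. By \eqref{id2} and Proposition \ref{interp}, there are $L_1$ and $C_1$ such that $u$, as well as each of its translates and dilates, satisfies
\begin{equation}\label{absorb}
\cE(u)\le\delta+\tfrac14\cE(u)+C_1\cE(u)^{q/p}+C_1\Big(\int_{\{\rho<L_1\}}\min\{|\phi|,1\}\Big)^2.
\end{equation}
Fix $e_0>0$ with $C_1e_0^{q/p-1}\le\frac14$, and then $L\ge L_1$ with $p\int_{\{\rho\ge L\}}U^q\le e_0/2$. We place $u$ as in Proposition \ref{weak}. Since $u\ge0$, \eqref{id} gives $\cE(u)\le\delta+e_0/2+C\delta^{1/2}\le e_0$. Then \eqref{absorb} yields $\cE(u)\le C\delta$.

By \eqref{id} and H\"older's inequality, the infimum of $\cE$ over the translates and dilates of $u$ is a continuous function of $u\in\cD^{1,p}(\R)$. By density, the theorem holds for all normalized $u\ge0$.

For a general normalized $u$ we may assume, after a reflection, that $t:=\|u^-\|_q^q/\|U\|_q^q\le\frac12$. The function $v:=(1-t)^{-1/q}u^+$ is normalized, and \eqref{sobolev} applied to $-u^-$ gives
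$$\delta(u)\ge(1-t)^{p/q}\delta(v)+\big((1-t)^{p/q}+t^{p/q}-1\big)\int_{\R}H(\nabla U)^p\ge c\big(\delta(v)+t\big).$$
On the other hand, by Young's inequality and \eqref{id2},
$$\int_{\R}U^{q-1}(v-u)\le Ct+\int_{\{v=0\}}U^q\le Ct+C\cR(v)\le Ct+C\cE(v).$$
Thus \eqref{id} gives $\cE(u)\le C\delta(u)+C\cE(v)$. We conclude by taking the infimum over translations and dilations.\qed

\subsection{Proof of Corollary \ref{cor}}
We may assume that $u$ is normalized. Since $0\in\mathcal M$, we may also assume that $\delta(u)$ is small. By Theorem \ref{main2}, it is then enough to estimate $\|\nabla\phi\|_p$ by $\cE(u)$ when $\cE(u)\le1$.
\begin{itemize}
\item {\it The elliptic case.} Taylor's formula gives $D(x,\nabla u)\ge c_H(b+|\nabla\phi|)^{p-2}|\nabla\phi|^2$. Hence $\|\nabla\phi\|_p^{\max\{2,p\}}\le C_H\cE(u)$, where for $p<2$ we use H\"older's inequality.

\item {\it The general case.} Fix $i$, and put $\Delta_h(x):=W(x+he_i)+W(x-he_i)-2W(x)$. This is nonnegative and nondecreasing in $h>0$. Testing the definition of $W^*$ at the points $\theta\pm he_i$, we get
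$$h|\zeta_i-\partial_iW(\theta)|\le\Gamma(\theta,\zeta)+\Delta_h(\theta).$$
Let $h\le1$. By homogeneity, $\Delta_h(\theta)\le\Delta_{2h}(r\theta)$ for $1\le r\le2$. The integral of $\Delta_{2h}$ over a cube containing $2K$ telescopes in $x_i$, and is at most $Ch^2$ because $W$ is locally Lipschitz. Thus $\int_{\partial K}\Delta_h\,d\theta\le Ch^2$. We take $\zeta=-\nabla u/b$, multiply by $b^p$ and integrate. By \eqref{D},
$$\int_{\R}b^{p-1}|\nabla\phi|\le C\big(h^{-1}\cE(u)+h\big).$$
By \eqref{point}, $|\nabla\phi|^p\le C\big(D(x,\nabla u)+b^{p-1}|\nabla\phi|\big)$. Optimizing in $h$, we obtain $\|\nabla\phi\|_p^{p}\le C\cE(u)^{1/2}$, which proves \eqref{stab}.

\item {\it Optimality.} Let $H$ be the $\ell^1$ norm, so that $\rho$ is the $\ell^\infty$ norm, and let $u_\e(x):=U(e^\e x_1,e^{-\e}x_2,x_3,\dots,x_N)$. This function is normalized. As $\nabla U$ is a.e.\ parallel to a coordinate axis,
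$$\delta(u_\e)=\frac{e^{p\e}+e^{-p\e}-2}N\int_{\R}H(\nabla U)^p=O(\e^2).$$
Since $u_\e\to U$, to bound the distance from $\mathcal M$ from below we need only consider those $V$ which are close to $U$; their centre $z$ satisfies $\rho(z)<\frac14$. In the box $(1,2)^2\times(-\frac12,\frac12)^{N-2}$, the direction of $\nabla u_\e$ switches from $e_1$ to $e_2$ across $\{x_2=e^{2\e}x_1\}$, and that of $\nabla V$ does so across $\{x_2-z_2=x_1-z_1\}$. The part of the box between these hyperplanes has measure at least $c\e$, whatever $z$ is, and there $|\nabla u_\e-\nabla V|\ge|\nabla u_\e|\ge c$. Hence $\|\nabla u_\e-\nabla V\|_p\ge c\e^{1/p}$, and no exponent below $2p$ is possible.\qed
\end{itemize}

\section{Proof of Theorem \ref{main1}}\label{sec-3}

From now on $H$ is elliptic. Then $\rho\in C^2(\R\setminus\{0\})$ and
\begin{equation}\label{dual}
\nabla H(-\nabla\rho)=-x/\rho.
\end{equation}
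We denote by $\langle\cdot,\cdot\rangle_*$ and $\|\cdot\|_*$ the scalar product and the norm of $L^2_*$.

\subsection{The spectral gap}
Let $\phi\in\mathcal T$. For small $\e$, let $u_\e>0$ be the normalized multiple of $U+\e\phi$. Since $\nabla\phi$ has compact support in $\R\setminus\{0\}$, Taylor's formula gives
$$\delta(u_\e)=\frac p2\e^2B(\phi)+o(\e^2),\qquad B(\phi):=Q(\phi)-(q-1)\|\phi\|_*^2+(q-p)\frac{\langle\phi,U\rangle_*^2}{\|U\|_*^2}.$$
For $u\ge0$ we have $\|u^{q/2}-U^{q/2}\|_2^2\le C\cR(u)$. Hence Theorem \ref{main2} and \eqref{id2} provide $(\lambda_\e,z_\e)$ with
$$\|u_\e^{q/2}-U_{\lambda_\e,z_\e}^{q/2}\|_2^2\le C\e^2B(\phi)+o(\e^2).$$
In particular $(\lambda_\e,z_\e)\to(1,0)$. The map $(\lambda,z)\mapsto U_{\lambda,z}^{q/2}\in L^2$ is differentiable at $(1,0)$, with linearly independent partial derivatives $-\frac q2U^{q/2-1}Z_j$. Moreover, for some $m\in\mathbb R$,
$$u_\e^{q/2}=U^{q/2}+\e\tfrac q2U^{q/2-1}(\phi-mU)+o(\e)\quad\hbox{in }L^2.$$
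It follows that $|\lambda_\e-1|+|z_\e|=O(\e)$. Dividing by $\e^2$ and letting $\e\to0$, we get
\begin{equation}\label{gap}
B(\phi)\ge c\,{\rm dist}_{L^2_*}\big(\phi,{\rm span}\{U,Z_0,\dots,Z_N\}\big)^2.
\end{equation}
In particular $Q(\phi)\ge(p-1)\|\phi\|_*^2$. Therefore $\cD^{1,2}_*$ embeds in $L^2_*$ and \eqref{gap} extends to $\cD^{1,2}_*$. This proves (iii).

\subsection{A wave decomposition on the Wulff shape}
By \eqref{dual},
$$\cA=b^{p-2}\big((p-1)\theta\otimes\theta+M\big),\qquad M:=D^2H(-\nabla\rho).$$
The matrix $M$ is $0$-homogeneous and nonnegative, and its kernel is spanned by $\nabla\rho$. We extend functions on $\partial K$ by $0$-homogeneity, so that $\theta\cdot\nabla Y=0$, and we set
$$\mathfrak a(Y,\tilde Y):=\int_{\partial K}M\nabla Y\cdot\nabla\tilde Y\,d\theta.$$
Since $\theta\cdot\nabla\rho=1$, $M$ is positive definite on $\theta^\perp$. Through the radial projection, $\mathfrak a$ is thus equivalent to the Dirichlet form of the sphere. It has an orthonormal basis of eigenfunctions $Y_k$ in $L^2(d\theta)$, with eigenvalues $0=\mu_0<\mu_1\le\mu_2\le\dots$, and each $Y_k$ is bounded by Moser's iteration. In polar coordinates
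$$Q(\phi)=\int_0^\infty b^{p-2}\Big((p-1)\int_{\partial K}(\partial_r\phi)^2d\theta+\frac1{r^2}\,\mathfrak a\big(\phi(r\,\cdot),\phi(r\,\cdot)\big)\Big)r^{N-1}dr.$$
This leads to the operators
$$\mathcal L_\mu\psi:=(p-1)\big(r^{N-1}b^{p-2}\psi'\big)'+(q-1)r^{N-1}U^{q-2}\psi-\mu r^{N-3}b^{p-2}\psi.$$
Differentiating the radial equation of $U$ with respect to the scale and to $r$, we find $\mathcal L_0Z_0=0$ and $\mathcal L_{N-1}U'=0$.

\begin{lemma}\label{ang}
We have $\mu_1=\dots=\mu_N=N-1$, with eigenspace spanned by $\partial_1\rho,\dots,\partial_N\rho$, and $\mu_{N+1}\ge N-1+c$.
\end{lemma}
\begin{proof}
Differentiating \eqref{dual}, we get $M\nabla\partial_i\rho=\partial_i(x/\rho)$. Since $\dive(x/\rho)=(N-1)/\rho$,
$$-\dive(M\nabla\partial_i\rho)=(N-1)\rho^{-2}\partial_i\rho$$
weakly in $\R\setminus\{0\}$. Testing with $\chi(\rho)Y$ shows that the linearly independent functions $\partial_i\rho$ are eigenfunctions with eigenvalue $N-1$.

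Let $Y$ be an eigenfunction of norm one, with eigenvalue $\mu$, orthogonal to them and to the constants. Put $\phi:=U'(\rho)Y$. Since $|U''|\le Cb/r$ and $\int_0^\infty r^{N-3}b^pdr<\infty$, cutting off near $0$ and $\infty$ and mollifying shows that $\phi\in\cD^{1,2}_*$. It is orthogonal to $U$, to $Z_0$ and to $Z_i=U'\partial_i\rho$. By $\mathcal L_{N-1}U'=0$ and (iii),
$$(\mu-N+1)\int_0^\infty r^{N-3}b^p\,dr=Q(\phi)-(q-1)\|\phi\|_*^2\ge c\int_0^\infty r^{N-1}U^{q-2}b^2\,dr.$$
Both integrals depend only on $N$ and $p$.
\end{proof}

For $\mu>0$, let $\gamma(\mu)$ be the positive root of
\begin{equation}\label{infty}
(p-1)\gamma^2+(N-p)\gamma=\mu.
\end{equation}
We define $\gamma_H:=\gamma(\mu_{N+1})$. Since $\gamma(N-1)=1$, Lemma \ref{ang} gives $\gamma_H\ge1+c$. For the Euclidean norm the $Y_k$ are the spherical harmonics, and $\mu_{N+1}=2N$.

Let $\phi$ be a local solution and put $\psi_k(r):=\int_{\partial K}\phi(r\theta)Y_k\,d\theta$. By density we may test \eqref{lin} with $\chi(\rho)Y_k$ for $\chi\in C^1_c(0,\infty)$. We obtain
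\begin{equation}\label{modes}
\mathcal L_{\mu_k}\psi_k=0\ \hbox{in }(0,\infty),\qquad\int_0^1r^{N-1}b^{p-2}|\psi_k'|^2dr<\infty.
\end{equation}

\subsection{The radial equations}
Written explicitly, $\mathcal L_\mu\psi=0$ reads
$$(p-1)r^2\psi''+\Big(N-1+\frac{N(p-2)}{1+r^{p'}}\Big)r\psi'+\Big(\frac{N(Np-N+p)}{p-1}\frac{r^{p'}}{(1+r^{p'})^2}-\mu\Big)\psi=0.$$
In the variable $r^{p'}$, both $0$ and $\infty$ are regular singular points. At infinity the characteristic powers $r^\gamma$ are given by \eqref{infty}, and at the origin by $(p-1)\gamma(\gamma+N-p')=\mu$.

For $\mu>0$ the roots of the last equation satisfy $\gamma_-<0<\gamma_+$ and $2\gamma_-<p'-N<2\gamma_+$. Near the origin $r^{N-1}b^{p-2}\simeq r^{N+1-p'}$. Hence the solutions for which the integral in \eqref{modes} is finite are exactly the multiples of the solution $\Psi_\mu$ with $\Psi_\mu\sim r^{\gamma_+}$ as $r\to0$.

\begin{itemize}
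\item {\it The case $k=0$.} Testing \eqref{lin} with functions of $\rho$ which are constant near the origin, we get
$$(p-1)r^{N-1}b^{p-2}\psi_0'(r)=-(q-1)\int_0^rU^{q-2}\psi_0\,s^{N-1}ds\to0\quad\hbox{as }r\to0.$$
The Wronskian $r^{N-1}b^{p-2}(\psi_0'Z_0-\psi_0Z_0')$ is constant, and it equals $o(1)+O(r^N|\psi_0|)$ as $r\to0$. Since $r^{N-1}\psi_0$ is integrable near $0$, the constant is zero. Thus $\psi_0$ is a multiple of $Z_0$.

\item {\it The case $1\le k\le N$.} Here $\mu_k=N-1$ and $\gamma_+=\frac1{p-1}$, so $\psi_k$ is a multiple of $U'$. By Lemma \ref{ang}, $\psi_kY_k$ is a linear combination of $Z_1,\dots,Z_N$.

\item {\it The case $k\ge N+1$.} Let $\mu=\mu_k>N-1$ and $w:=(p-1)r^{N-1}b^p(\Psi_\mu/b)'$. Since $\mathcal L_{N-1}b=0$,
$$w'=(\mu-N+1)r^{N-3}b^{p-1}\Psi_\mu,\qquad w(0^+)=0.$$
As long as $\Psi_\mu>0$, both $w$ and $\Psi_\mu/b$ increase. Hence $\Psi_\mu>0$ on $(0,\infty)$, and $w$ is positive and increasing. If $\Psi_\mu$ behaved at infinity like $r^\gamma$, with $\gamma$ the negative root of \eqref{infty}, we would have $w=O(r^{\gamma-1})\to0$, a contradiction. Therefore
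\begin{equation}\label{grow}
\Psi_\mu(r)\sim A_\mu r^{\gamma(\mu)}\ \hbox{as }r\to\infty,\qquad A_\mu>0,\quad\gamma(\mu)\ge\gamma_H.
\end{equation}
\end{itemize}

Assume now \eqref{growth}. Since $\psi_0$ is bounded, $\int_{\{\rho<R\}}\phi=O(R^N)$. As $|\phi|=\phi+2\phi^-$, along a sequence $R\to\infty$ we have
$$\int_0^R|\psi_k|r^{N-1}dr\le\|Y_k\|_\infty\int_{\{\rho<R\}}|\phi|\,dx=o(R^{N+\gamma_H}).$$
By \eqref{grow}, $\psi_k=0$ for every $k\ge N+1$. Hence $\phi$ is a linear combination of $Z_0,\dots,Z_N$. Conversely, such combinations are bounded, so they satisfy \eqref{growth}. This proves (i).

Finally, the function $\Psi_{\mu_{N+1}}(\rho)Y_{N+1}$ is locally bounded, has locally finite energy and solves \eqref{lin} in $\R\setminus\{0\}$. Every element of $\mathcal T$ is the sum of a function supported away from the origin and of a function of $\rho$. Against the latter both sides of \eqref{lin} vanish, because $Y_{N+1}$ has zero mean. We have thus found a local solution, and by \eqref{grow} it is unbounded and $O(|x|^{\gamma_H})$. This proves (ii).\qed

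\end{document}
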